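\documentclass[10pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\oB}{\overline{B}}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\title[Equality and attainment of conformal dimensions]{Equality and attainment of conformal dimensions through weak tangents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
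We prove that the conformal Assouad dimension of any compact doubling metric space is the maximum of the conformal Hausdorff dimensions of its weak tangents. It follows that the two dimensions agree for every compact quasiself-similar space, and for every self-similar set with the open set condition. Moreover, all quasisymmetric images of such a space have positive Hausdorff measure at the critical exponent. This removes both connectivity assumptions from a theorem of Eriksson-Bique.

Under an additional recurrence condition, we show that the conformal Hausdorff dimension is attained if and only if the Ahlfors regular conformal dimension is attained. The condition holds for self-similar sets and for boundaries of hyperbolic groups, and it cannot be omitted.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper compares three versions of conformal dimension. We ask when their values agree, and when the corresponding minimization problems have solutions. We begin with the definitions.

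\begin{definition}
Let $\eta:[0,\infty)\to[0,\infty)$ be a homeomorphism. An injective map $f$ between metric spaces is \emph{$\eta$-quasisymmetric} if
\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\leq \eta\left(\frac{d(x,y)}{d(x,z)}\right)\qquad\text{whenever } x\neq z.
\]
We write $X\sim_{q.s.}Y$ if $Y$ is the image of $X$ under such a map, for some $\eta$.
\end{definition}

Let $\dim_H$ denote Hausdorff dimension, $\cH^p$ Hausdorff measure, and
$\cH^p_\infty(A)=\inf\{\sum_i\diam(A_i)^p: A\subset\bigcup_iA_i\}$
Hausdorff content. A space is \emph{$p$-homogeneous} if there is a $K\geq1$ such that $|A|\leq K(s/t)^p$ whenever $0<t\leq s$ and all distances between distinct points of the subset $A$ lie in $[t,s]$. The Assouad dimension $\dim_A$ is the infimum of such $p$, and a space is \emph{doubling} if this is finite. A compact space $Y$ is \emph{$p$-Ahlfors regular} if $\cH^p(B(y,r))$ is comparable to $r^p$ for all $y\in Y$ and $0<r\leq\diam(Y)$. Set
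\begin{align*}
\dim_{CH}(X)&=\inf\{\dim_H(Y):X\sim_{q.s.}Y\},\\
\dim_{CA}(X)&=\inf\{\dim_A(Y):X\sim_{q.s.}Y\},\\
\dim_{CAR}(X)&=\inf\{\dim_H(Y):X\sim_{q.s.}Y,\ Y\text{ Ahlfors regular}\}.
\end{align*}
The first is the conformal dimension of Pansu \cite{Pa}; for the others see \cite{KL,BP} and the book \cite{MT}. These numbers are listed in nondecreasing order. The last two agree for compact uniformly perfect spaces \cite[Proposition 2.2.6]{MT}. The first two can differ, even for attractors of similarities.

\begin{example}\label{ex:overlap}
There are self-similar sets $X\subset\R$ with overlaps for which $\dim_H(X)<1=\dim_A(X)$; see \cite{FHOR}. Such a set has a weak tangent containing an interval \cite{FY}. Hence $\dim_{CH}(X)<1=\dim_{CA}(X)$.
\end{example}

Answering a question of Murugan \cite{Mu}, Eriksson-Bique \cite{EB} proved that the three dimensions coincide if $X$ is compact, quasiself-similar, connected and locally connected. He also proved this for combinatorially Loewner spaces. See \cite{Ty26} for a recent survey.

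Our first theorem identifies the relation between $\dim_{CH}$ and $\dim_{CA}$ with neither self-similarity nor connectivity assumed. A \emph{weak tangent} of $(X,d)$ is a complete pointed Gromov--Hausdorff limit of spaces $(X,d/r_n,x_n)$, where $x_n\in X$ and $r_n\to0$.

\begin{theorem}\label{thm:tangent}
If $X$ is a compact doubling metric space, then
\[
\dim_{CA}(X)=\max\{\dim_{CH}(T):T\text{ is a weak tangent of }X\}.
\]
Moreover, if $Q=\dim_{CA}(X)>0$, then some weak tangent contains a compact set $Z$ of positive diameter such that, for every $\eta$ and every $\eta$-quasisymmetric map $f$ defined on $Z$,
\begin{equation}\label{eq:content}
\cH^Q_\infty(f(Z))\geq\left(\frac{\diam f(Z)}{4\eta(60)^2}\right)^Q.
\end{equation}
\end{theorem}

This is the conformal counterpart of the theorem that Assouad dimension is the largest Hausdorff dimension of a weak tangent, due to Furstenberg \cite{Fu}; see also \cite{KOR}. The closest conformal result is that of Keith and Laakso \cite{KL}. If $X$ is $Q$-Ahlfors regular and $Q=\dim_{CA}(X)\geq 1$, they find a weak tangent with a curve family of positive modulus. That tangent has conformal Hausdorff dimension $Q$ by \cite{Pa,Ty}. Theorem \ref{thm:tangent} does not require a metric of minimal dimension to exist.

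We apply this to \emph{piecewise quasiself-similar} spaces. In these, each ball is covered by boundedly many pieces, and each piece can be enlarged to a subset of definite size by a uniformly quasisymmetric map (Definition \ref{def:pqss}). The class contains all the quasiself-similar spaces of \cite{EB} and all self-similar sets with the open set condition.

\begin{theorem}\label{thm:equality}
If $X$ is a compact piecewise quasiself-similar metric space, then
\[
\dim_{CH}(X)=\dim_{CA}(X).
\]
If $X$ is uniformly perfect, this number also equals $\dim_{CAR}(X)$. If $Q=\dim_{CA}(X)>0$, then for each $\eta$ there is a $c>0$ such that $\cH^Q_\infty(Y)\geq c\diam(Y)^Q$ for every $\eta$-quasisymmetric image $Y$ of $X$.
\end{theorem}

Uniform perfectness is necessary for $X$ to have any Ahlfors regular image of positive dimension. Example \ref{ex:overlap} shows that the open set condition cannot simply be dropped. The bound at the critical exponent was obtained in \cite{EB} for combinatorially Loewner spaces.

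Once the infima agree, one can ask whether they are attained simultaneously. We prove this for \emph{recurrent} spaces, in which every point has a neighborhood that reappears in every ball (Definition \ref{def:rec}). The result extends to the \emph{lower dimension} $\dim_L(Y)$. This is the supremum of those $p$ for which there is a $c>0$ such that at least $c(R/r)^p$ balls of radius $r$ are needed to cover any ball of radius $R$, for $0<r<R\leq\diam(Y)$. Compact doubling spaces satisfy $\dim_L\leq\dim_H$ \cite[Lemma 2.2]{KLV}.

\begin{theorem}\label{thm:attain}
Let $X$ be compact, piecewise quasiself-similar and recurrent, and suppose that $Q=\dim_{CA}(X)>0$. Then $\dim_L(Y)\geq Q$ for every $Y\sim_{q.s.}X$, and the following are equivalent.
\begin{enumerate}
\item There is a $Q$-Ahlfors regular space $Y\sim_{q.s.}X$.
\item There is a space $Y\sim_{q.s.}X$ with $\dim_H(Y)=Q$.
\item For some fixed $\eta$, there are $\eta$-quasisymmetric images $Y_n$ of $X$ with $\dim_L(Y_n)\to Q$.
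\end{enumerate}
\end{theorem}

Without recurrence, (2) does not imply (1); see Example \ref{ex:comb}. Work on attainment has mostly concerned condition (1), as in \cite{BK05,AEBR,AEB}. Theorem \ref{thm:attain} transfers such results to Pansu's original definition. The following two corollaries come from theorems of Anttila and Eriksson-Bique, and of Bonk and Kleiner, respectively.

\begin{corollary}\label{cor:carpet}
Let $S$ be the standard Sierpi\'nski carpet and let $k\geq2$. Every $Y\sim_{q.s.}S^k$ satisfies $\dim_H(Y)>\dim_{CH}(S^k)$.
\end{corollary}

\begin{corollary}\label{cor:groups}
Let $G$ be a non-elementary hyperbolic group, and let $Y\sim_{q.s.}\partial G$.
\begin{enumerate}
\item If $\dim_H(Y)=\dim_{CH}(\partial G)=Q>1$, then $\partial G$ is quasisymmetric to a $Q$-Ahlfors regular $Q$-Loewner space.
\item If $\dim_H(Y)$ equals the topological dimension $n\geq1$ of $\partial G$, then $\partial G$ is quasisymmetric to the standard $n$-sphere.
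\end{enumerate}
\end{corollary}

We now describe the proofs. Two tools come from \cite{EB}: an admissibility condition for weights on balls of different sizes, and the substitution of one weight into another. The first builds on the work of Pansu and Tyson \cite{Pa,Ty}. We apply these tools to continua in a tangent and to finite chains in $X$, so that $X$ need not contain any curves.

The main observation is that a finite admissible weight on a tangent remains admissible on nearby rescalings of $X$. A quasisymmetry of the tangent is used only to produce the weight, and its distortion plays no further role. Thus, if every tangent had modulus less than one, compactness would give a uniform gain at all small scales of $X$. Iterating this gain contradicts the description of $\dim_{CA}$ as a critical exponent, due to Carrasco Piaggio \cite{CP} and, in the generality needed here, Murugan \cite{Mu}.

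For attainment, we first show that every ball in every image of $X$ has large $Q$-content. If the dimension of the image is close to $Q$, then content is almost additive on a long range of scales inside some ball. Blowing up produces $Q$-homogeneous metrics on neighborhoods in $X$, and we glue these together. The middle step is related to the study of minimal microsets in \cite{FHKY} and to the dimension estimates in \cite{Az}. Blow-ups of metrics that are already Ahlfors regular are used in \cite{BK05,AEB}.

\subsection{Outline}
Section \ref{sec:notation} contains terminology and the self-similarity conditions. Section \ref{sec:moduli} introduces the two moduli that we use. Theorem \ref{thm:tangent} is proved in Section \ref{sec:tangents}. Theorems \ref{thm:equality} and \ref{thm:attain} and the corollaries are proved in Section \ref{sec:selfsim}.

\section{Notation and basic properties}\label{sec:notation}

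\subsection{Basic terminology}
Open and closed balls are written $B(x,r)$ and $\oB(x,r)$. A set is \emph{$t$-separated} if distinct points in it are at distance at least $t$. A compact space $X$ is \emph{uniformly perfect} if there is an $a\in(0,1)$ such that for all $x\in X$ and $0<r\leq\diam(X)$ some $y$ satisfies $ar\leq d(x,y)\leq r$. We write $A\lesssim B$ for $A\leq CB$ with a constant $C$, and $A\asymp B$ if also $B\lesssim A$.

A \emph{continuum} is a compact connected set. An \emph{$\epsilon$-chain} is the set of points of a finite sequence whose consecutive terms are at distance at most $\epsilon$. In a compact space, the nonempty compact subsets form a compact space under Hausdorff distance. A Hausdorff limit of continua, or of $\epsilon_n$-chains with $\epsilon_n\to0$, is a continuum.

We also use Gromov's compactness theorem \cite{Gr}: uniformly doubling compact spaces of bounded diameter embed isometrically into one compact space.

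\subsection{Quasisymmetries}
Quasisymmetric maps preserve doubling quantitatively \cite[Theorem 10.18]{He}. If the domain has two points, then $\eta(1)\geq1$. If $f$ is $\eta$-quasisymmetric and $A\subset B$ are bounded sets of positive diameter in its domain, then by \cite[Proposition 10.8]{He}
\begin{equation}\label{eq:dist}
\frac{1}{2\eta\left(\frac{\diam B}{\diam A}\right)}\leq\frac{\diam f(A)}{\diam f(B)}\leq\eta\left(\frac{2\diam A}{\diam B}\right).
\end{equation}
The next lemma is a standard form of the Arzel\`a--Ascoli theorem.

\begin{lemma}\label{lem:limit}
Let $W,W'$ be compact spaces, and let compact sets $A_n\subset W$ converge to $F$ with $\diam(F)>0$. Let $f_n:A_n\to W'$ be $\eta$-quasisymmetric with $\inf_n\diam f_n(A_n)>0$. Then there is an $\eta$-quasisymmetric map $f:F\to W'$ whose image is the limit of a subsequence of $f_n(A_n)$.
\end{lemma}
\begin{proof}
A subsequence of the graphs converges in $W\times W'$. Apply \eqref{eq:dist} to two-point subsets of $A_n$. It shows that, for $a_n,b_n\in A_n$, we have $d(a_n,b_n)\to0$ if and only if $d(f_n(a_n),f_n(b_n))\to0$. So the limit is the graph of an injective map on $F$, and the quasisymmetry inequality passes to the limit.
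\end{proof}

\begin{definition}
Let $Q>0$. A compact space $F$ of positive diameter is \emph{$Q$-incompressible} if for each $\eta$ there is a $c>0$ such that $\cH^Q_\infty(f(F))\geq c(\diam f(F))^Q$ for all $\eta$-quasisymmetric maps $f$ defined on $F$.
\end{definition}

Such a space has $\dim_{CH}(F)\geq Q$. By composing maps and using \eqref{eq:dist}, we see that a compact space which contains a quasisymmetric copy of a $Q$-incompressible space is itself $Q$-incompressible.

\subsection{Piecewise quasiself-similarity and recurrence}
In this subsection $X$ is compact and has at least two points.

\begin{definition}\label{def:pqss}
The space $X$ is \emph{piecewise quasiself-similar} if there are $M\geq1$, $\delta>0$ and $\eta$ with the following property. Every ball $B(x,r)$ is covered by at most $M$ compact sets of diameter at most $Mr$. Each of these sets is either a point, or has an $\eta$-quasisymmetric map into $X$ whose image has diameter at least $\delta\diam(X)$.
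\end{definition}

In \cite{EB}, $X$ is called quasiself-similar if each open ball has an $\eta$-quasisymmetric map onto an open subset of $X$ of definite diameter. This implies Definition \ref{def:pqss}, with $\oB(x,r)$ as the only piece. Indeed, if this closed ball has diameter $s>0$, restrict to it the map given for $B(x,2s)$ and use \eqref{eq:dist}.

\begin{lemma}\label{lem:doubling}
A piecewise quasiself-similar space is doubling.
\end{lemma}
\begin{proof}
By \eqref{eq:dist}, an $r/2$-separated subset of a piece for $B(x,r)$ is mapped to a $\delta\diam(X)/(2\eta(2M))$-separated subset of $X$. By compactness its cardinality is bounded independently of $x$ and $r$.
\end{proof}

\begin{definition}\label{def:rec}
The space $X$ is \emph{recurrent} if every point has a compact neighborhood $F$ for which there are $\delta>0$ and $\eta$ with the following property. For all $x\in X$ and $0<r\leq\diam(X)$, there is an $\eta$-quasisymmetric map $F\to B(x,r)$ whose image has diameter at least $\delta r$.
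\end{definition}

A recurrent space is uniformly perfect, since $\diam B(x,r)\geq\delta r$.

\begin{example}\label{ex:osc}
A self-similar set $X\subset\R^n$ with the open set condition satisfies both definitions. For $r<\diam(X)$, only boundedly many of the maximal cylinder sets of diameter at most $r$ meet $B(x,r)$; see \cite[Section 9.2]{Fa}. Each of them is similar to $X$. Also, $B(x,r)$ contains a cylinder set of diameter comparable to $r$.
\end{example}

\begin{example}\label{ex:group}
The boundary of a non-elementary hyperbolic group $G$, with a visual metric $d\asymp e^{-\epsilon(\cdot|\cdot)}$, also satisfies both definitions. We use the standard facts in \cite{GH}. Given $x\in\partial G$ and $0<r\leq\diam(\partial G)$, consider a geodesic ray from the base point $o$ to $x$. Let $g^{-1}o$ be a vertex on it at distance $n=\epsilon^{-1}\log(1/r)+O(1)$ from $o$. Tree approximation gives
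\[
(gy|gz)=(y|z)+n-\min\{n,(x|y)\}-\min\{n,(x|z)\}+O(1),
\]
and hence
\[
d(gy,gz)\asymp\frac{r\,d(y,z)}{(r+d(x,y))(r+d(x,z))}.
\]
So $g$ multiplies distances in $\oB(x,r)$ by $1/r$, up to a constant factor, and $g(B(x,r))\supset B(gx,r_0)$ for a uniform $r_0>0$. Since $\partial G$ is compact and perfect, balls of radius $r_0$ have diameters bounded below. This gives Definition \ref{def:pqss}.

All orbits in $\partial G$ are dense. Therefore each point has a compact neighborhood $F$, and finitely many elements $g_l\in G$, such that every ball of radius $r_0$ contains some $g_l(F)$. Each $g_l$ is bi-Lipschitz, so the maps $g^{-1}g_l$ give Definition \ref{def:rec}.
\end{example}

\section{Discrete moduli}\label{sec:moduli}

\subsection{Modulus of an annulus}
Let $X$ be compact and doubling. Fix $h>0$, an $h$-separated set $N\subset X$, and $\Lambda\geq1$. Let $\cP(x,r)$ be the family of $\Lambda h$-chains in $N$ which meet both $B(x,r)$ and $X\setminus B(x,2r)$. A function $\sigma:N\to[0,\infty)$ is \emph{admissible} for $\cP(x,r)$ if $\sum_{v\in P}\sigma(v)\geq1$ for all $P\in\cP(x,r)$. For $p>0$ set
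\[
m_p(x,r)=\inf\Big\{\sum_{v\in N}\sigma(v)^p:\sigma\text{ is admissible for }\cP(x,r)\Big\}.
\]
Members of $\cP(x,r)$ have diameter at least $r$. By following a chain from $B(x,r)$ until it first leaves $B(x,2r)$, we obtain:
\begin{equation}\label{eq:truncate}
\text{if $\Lambda h\leq r$, each $P\in\cP(x,r)$ contains some $P'\in\cP(x,r)$ with $P'\subset B(x,3r)$.}
\end{equation}

\subsection{Relationship to conformal dimension}
Fix $a,\lambda>1$ and an increasing sequence of maximal $a^{-k}$-separated sets $N_k\subset X$. Join distinct $v,w\in N_k$ by an edge if $B(v,\lambda a^{-k})\cap B(w,\lambda a^{-k})\neq\emptyset$. Let $M_{p,k}$ be the supremum, over $n\geq0$ and $x\in N_n$, of the $p$-modulus of the paths in $N_{n+k}$ from $B(x,a^{-n})$ to $X\setminus B(x,2a^{-n})$. Here modulus is defined with functions on vertices, as above.

\begin{theorem}[Murugan \cite{Mu}]\label{thm:murugan}
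If $X$ is a compact doubling metric space, then
\[
\dim_{CA}(X)=\inf\{p>0:\liminf_{k\to\infty}M_{p,k}=0\}.
\]
\end{theorem}

The paths in question belong to $\cP(x,a^{-n})$ for $N=N_{n+k}$, $h=a^{-n-k}$ and $\Lambda=2\lambda$. From now on we fix this $\Lambda$. Thus $\dim_{CA}(X)\leq p$ as soon as $m_p(x,r)\to0$ for $r/h\to\infty$, uniformly in $x$, $N$ and $r\leq1$.

\subsection{A modulus with balls of different sizes}
The following definition adapts the strong admissibility of \cite{EB}.

\begin{definition}
A \emph{weight} on a metric space $Z$ is a finite list $w=(z_i,r_i,\rho_i)_i$ of centers $z_i\in Z$, radii $r_i>0$ and masses $\rho_i\geq0$. Its \emph{$p$-energy} is $\sum_i\rho_i^p$. For a compact set $E\subset Z$, let $\ell_w(E)$ be the maximum of $\sum_{i\in I}\rho_i$ over the index sets $I$ that satisfy
\begin{equation}\label{eq:sep}
\dist(z_i,E)<r_i\quad\text{and}\quad d(z_i,z_j)>3(r_i+r_j)\qquad\text{for all $i\in I$ and $j\in I\setminus\{i\}$.}
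\end{equation}
For a family $\Gamma$ of compact sets, $\Mod_p(\Gamma)$ is the infimum of the $p$-energies of weights which have all radii at most $1/5$ and satisfy $\ell_w(E)\geq1$ for all $E\in\Gamma$.
\end{definition}

The conditions in \eqref{eq:sep} are finitely many strict inequalities. This gives the following stability property.

\begin{lemma}\label{lem:stable}
Suppose that $E_n\to E$ in Hausdorff distance. Suppose also that the weights $w_n$ have the same radii and masses as $w$, and that their centers converge to those of $w$. Then $\ell_{w_n}(E_n)\geq\ell_w(E)$ for all large $n$. \qed
\end{lemma}

Let $\Gamma_b(F)$ denote the family of continua in $F$ of diameter at least $b$. The next estimate is a version of the upper bounds in \cite{Pa,Ty,EB}.

\begin{proposition}\label{prop:upper}
Let $Z$ be compact with $\diam(Z)\leq6$. Let $F\subset Z$ be compact with positive diameter, and let $0<b\leq1$ and $p>0$. If $f$ is an $\eta$-quasisymmetric map on $F$ and $K=4\eta(60/b)^2$, then
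\[
\min\{1,\Mod_p(\Gamma_b(F))\}\leq K^p\,\frac{\cH^p_\infty(f(F))}{(\diam f(F))^p}.
\]
\end{proposition}
\begin{proof}
Normalize $\diam f(F)=1$. Suppose that $K^p\cH^p_\infty(f(F))<\theta<1$. It suffices to show that $\Mod_p(\Gamma_b(F))\leq\theta$.

By compactness, $f(F)$ has a finite cover by relatively open sets $V_i$ with $\sum_i(K\diam V_i)^p<\theta$. Put $W_i=f^{-1}(V_i)$, and discard those $W_i$ which meet no member of $\Gamma_b(F)$. The remaining ones have positive diameter. Choose $z_i\in W_i$, and define $w$ by
\[
r_i=2\diam W_i,\qquad\rho_i=K\diam V_i.
\]
The energy of $w$ is less than $\theta$. If some $r_i>1/5$, then \eqref{eq:dist} gives $\diam V_i\geq1/(2\eta(60))$, so that $\rho_i\geq1$. This is impossible, and thus all radii are at most $1/5$.

Let $E\in\Gamma_b(F)$. Go through the indices with $W_i\cap E\neq\emptyset$ in order of decreasing radius. Select an index whenever doing so preserves \eqref{eq:sep}, and let $I$ be the selected set. If $j$ is rejected, then some $i\in I$ has $r_i\geq r_j$ and $d(z_i,z_j)\leq6r_i$. Hence the sets $W_i^*=F\cap B(z_i,7r_i)$, $i\in I$, cover $E$.

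We have $W_i\subset W_i^*$ and $\diam W_i^*\leq28\diam W_i$. So \eqref{eq:dist} gives $\diam f(W_i^*)\leq2\eta(28)\diam V_i$. Since $f(E)$ is connected, another use of \eqref{eq:dist} yields
\[
\frac1{2\eta(6/b)}\leq\diam f(E)\leq\sum_{i\in I}\diam f(W_i^*)\leq\frac{2\eta(28)}{K}\sum_{i\in I}\rho_i.
\]
By the choice of $K$, we get $\ell_w(E)\geq1$.
\end{proof}

\section{Weak tangents}\label{sec:tangents}

Throughout this section, $X$ is compact and doubling.

\subsection{Uniform bound for annuli}
The following is a version for chains of the condition of uniformly small moduli in \cite{EB}.

\begin{definition}\label{def:small}
The space $X$ has \emph{uniformly small $p$-moduli} if there are $\theta\in(0,1)$, $\delta\in(0,1/5)$ and $r_0>0$ such that, for all $x\in X$ and $0<r\leq r_0$, there is a weight $w$ on $X$ with the following properties.
\begin{enumerate}
\item Its radii lie in $[\delta r,r/5]$, and its $p$-energy is at most $\theta$.
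\item Every $\delta r$-chain $P\subset\oB(x,3r)$ with $\diam(P)\geq r$ satisfies $\ell_w(P)\geq1$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:iterate}
If $p>0$ and $X$ has uniformly small $p$-moduli, then $\dim_{CA}(X)<p$.
\end{proposition}
\begin{proof}
Let $X$ be $\nu$-homogeneous with constant $K$. Choose $\alpha>0$ with $\theta\delta^{-\alpha}\leq1$. Put $L=\Lambda/\delta$ and $C=K(2L)^\nu L^\alpha$. Fix $h$ and $N$. We claim that
\begin{equation}\label{eq:decay}
m_p(x,r)\leq C(r/h)^{-\alpha}\qquad\text{for all $x\in X$ and $h\leq r\leq r_0$.}
\end{equation}
We prove this for $r\leq5^kLh$ by induction on $k$. If $r\leq Lh$, the indicator function of $N\cap B(x,r)$ is admissible. It gives $m_p(x,r)\leq K(2L)^\nu$, which settles the case $k=0$.

Now let $Lh<r\leq\min\{5^{k}Lh,r_0\}$, and take $w=(z_i,r_i,\rho_i)_i$ from Definition \ref{def:small}. Then $\Lambda h\leq\delta r\leq r_i\leq r/5$, so the induction hypothesis applies to each pair $(z_i,r_i)$. Let $\sigma_i$ be admissible for $\cP(z_i,r_i)$, and put $\sigma=\max_i\rho_i\sigma_i$.

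We check that $\sigma$ is admissible for $\cP(x,r)$. By \eqref{eq:truncate} it suffices to consider $P\in\cP(x,r)$ with $P\subset B(x,3r)$. This is a $\delta r$-chain of diameter at least $r$. So there is an index set $I$ which satisfies \eqref{eq:sep} for $P$ and has $\sum_{i\in I}\rho_i\geq1$. For $i\in I$, the chain $P$ meets $B(z_i,r_i)$. It is not contained in $B(z_i,2r_i)$, because $4r_i<r$. By \eqref{eq:truncate}, it contains some $P_i\in\cP(z_i,r_i)$ with $P_i\subset B(z_i,3r_i)$. The chains $P_i$ are disjoint by \eqref{eq:sep}, and thus
\[
\sum_{v\in P}\sigma(v)\geq\sum_{i\in I}\rho_i\sum_{v\in P_i}\sigma_i(v)\geq1.
\]
Since $\sigma^p\leq\sum_i\rho_i^p\sigma_i^p$, taking the infimum over the $\sigma_i$ gives
\[
m_p(x,r)\leq\sum_i\rho_i^p\,m_p(z_i,r_i)\leq\theta C(\delta r/h)^{-\alpha}\leq C(r/h)^{-\alpha}.
\]
This proves \eqref{eq:decay}.

Next we lower the exponent. Choose $q\in(0,p)$ so close to $p$ that $\beta=\alpha q/p-\nu(1-q/p)>0$. Let $\Lambda h\leq r\leq r_0$. By \eqref{eq:truncate}, an admissible function stays admissible when it is set to zero outside $B(x,3r)$. H\"older's inequality therefore gives
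\[
m_q(x,r)\leq m_p(x,r)^{q/p}\,|N\cap B(x,3r)|^{1-q/p}\lesssim(r/h)^{-\beta}.
\]
Finally, let $r_0<r\leq1$. Fix a finite cover of $X$ by balls $B(y_j,r_0/4)$. Each member of $\cP(x,r)$ belongs to some $\cP(y_j,r_0/4)$. Taking a maximum of admissible functions gives $m_q(x,r)\leq\sum_jm_q(y_j,r_0/4)$. This is again $\lesssim(r/h)^{-\beta}$ once $r/h$ is large. Theorem \ref{thm:murugan} now shows that $\dim_{CA}(X)\leq q<p$.
\end{proof}

\subsection{A tangent with large modulus}

\begin{proposition}\label{prop:Z}
Suppose that $Q=\dim_{CA}(X)>0$. There are $x_n\in X$ and $r_n\to0$ such that the spaces $Z_n=(\oB(x_n,3r_n),d/r_n)$ converge, in the Gromov--Hausdorff sense, to a compact space $Z$ with the following properties.
\begin{enumerate}
\item $\Mod_Q(\Gamma_1(Z))\geq1$.
\item If $Z$ is a countable union of closed sets $F_j$, then some $F_j$ is $Q$-incompressible.
\end{enumerate}
\end{proposition}
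\begin{proof}
By Proposition \ref{prop:iterate}, $X$ does not have uniformly small $Q$-moduli. So for each $n\geq6$ there are $x_n\in X$ and $r_n\leq1/n$ for which no weight satisfies the conditions of Definition \ref{def:small} with $\theta=1-1/n$ and $\delta=1/n$. Embed the spaces $Z_n$ in one compact space, and pass to a subsequence which converges to a set $Z$. Note that $\diam(Z)\leq6$. All distances below are the rescaled ones.

Suppose that (1) fails. Then there is a weight $w$ on $Z$, with radii at most $1/5$ and energy less than $1$, such that $\ell_w\geq1$ on $\Gamma_1(Z)$. Move its centers to nearest points of $Z_n$ to obtain a weight $w_n$. For large $n$, the radii of $w_n$ lie in $[1/n,1/5]$ and its energy is at most $1-1/n$. By the choice of $x_n$ and $r_n$, there must be a $1/n$-chain $P_n\subset Z_n$ with $\diam(P_n)\geq1$ and $\ell_{w_n}(P_n)<1$. A subsequence of these chains converges to some $E\in\Gamma_1(Z)$. Since $\ell_w(E)\geq1$, this contradicts Lemma \ref{lem:stable}.

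For (2), it suffices by Proposition \ref{prop:upper} to find $j,k\geq1$ with $\Mod_Q(\Gamma_{1/k}(F_j))>0$. Suppose that there are none. For each $j,k\geq1$ choose a weight $w_{j,k}$, with radii at most $1/5$ and energy less than $2^{-j-k}$, such that $\ell_{w_{j,k}}\geq1$ on $\Gamma_{1/k}(F_j)$.

Let $E\in\Gamma_1(Z)$. By Baire's theorem there are $z\in E$, $j\geq1$ and $k\geq3$ with $E\cap\oB(z,1/k)\subset F_j$. By the boundary bumping theorem, the component of $z$ in $E\cap\oB(z,1/k)$ has diameter at least $1/k$. Hence $\ell_{w_{j,k}}(E)\geq1$.

The sets $\{E:\ell_{w_{j,k}}(E)\geq1\}$ are open by Lemma \ref{lem:stable}, and they cover the compact space $\Gamma_1(Z)$. Take a finite subcover and concatenate the corresponding weights. The resulting weight has energy less than $1$, which contradicts (1).
\end{proof}

\subsection{Proof of the tangent formula}

\begin{proof}[Proof of Theorem \ref{thm:tangent}]
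Weak tangents exist because $X$ is doubling. Each weak tangent $T$ satisfies $\dim_{CH}(T)\leq\dim_{CA}(T)\leq\dim_{CA}(X)$ by \cite[Proposition 6.1.7]{MT}. This proves the theorem when $Q=0$.

If $Q>0$, take $x_n$, $r_n$ and $Z$ from Proposition \ref{prop:Z}. A subsequence of $(X,d/r_n,x_n)$ converges to a weak tangent $T$, which contains an isometric copy of $Z$. Since $\Gamma_1(Z)$ has positive modulus, it is nonempty, and so $\diam(Z)\geq1$. Proposition \ref{prop:upper} with $F=Z$ and $b=1$ gives \eqref{eq:content}. In particular, $\dim_{CH}(T)\geq Q$.
\end{proof}

\section{Piecewise quasiself-similar spaces}\label{sec:selfsim}

\subsection{Equality of the dimensions}

\begin{proposition}\label{prop:cover}
Let $X$ be piecewise quasiself-similar with $Q=\dim_{CA}(X)>0$. If $X$ is a finite union of compact sets $X_i$, then some $X_i$ is $Q$-incompressible.
\end{proposition}
\begin{proof}
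By Lemma \ref{lem:doubling}, we may take $Z_n\to Z$ from Proposition \ref{prop:Z}, with all these spaces embedded in one compact space. Intersect $Z_n$ with the pieces that cover $B(x_n,4r_n)$, and discard empty intersections. Along a subsequence, the number of resulting sets $A_{n,j}$ is constant and $A_{n,j}\to F_j$ for each $j$. Then $Z=\bigcup_jF_j$.

Suppose that $\diam(F_j)>0$. The pieces have rescaled diameter at most $4M$. So, by \eqref{eq:dist}, their maps into $X$ send the sets $A_{n,j}$ to sets whose diameters are bounded below for large $n$. Lemma \ref{lem:limit} gives a quasisymmetric map $f_j:F_j\to X$.

Thus $Z$ is the union of finitely many points and the closed sets $f_j^{-1}(X_i)$. One of these sets is $Q$-incompressible by Proposition \ref{prop:Z}. It embeds quasisymmetrically in $X_i$, so $X_i$ is $Q$-incompressible as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
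If $Q=\dim_{CA}(X)=0$, then also $\dim_{CH}(X)=0$. If $Q>0$, then Proposition \ref{prop:cover} shows that $X$ is $Q$-incompressible. This is the asserted content bound, and it implies $\dim_{CH}(X)\geq Q$. The statement about $\dim_{CAR}$ follows from \cite[Proposition 2.2.6]{MT}.
\end{proof}

Recurrence spreads the content bound to all balls. For $X$ as in Theorem \ref{thm:attain}, fix finitely many neighborhoods $F_1,\dots,F_n$ from Definition \ref{def:rec} whose interiors cover $X$. We may use the same $\eta$ and $\delta$ for all of them.

\begin{lemma}\label{lem:balls}
Let $X$ be as in Theorem \ref{thm:attain}. For each $\eta_0$ there are $\eta_1$ and $\delta_1,c>0$ such that the following holds for every $\eta_0$-quasisymmetric image $Y$ of $X$. If $y\in Y$ and $0<s\leq\diam(Y)$, then each $F_i$ has an $\eta_1$-quasisymmetric map into $B(y,s)$ whose image has diameter at least $\delta_1s$. Moreover,
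\begin{equation}\label{eq:lowerreg}
\cH^Q_\infty(B(y,s))\geq cs^Q.
\end{equation}
\end{lemma}
\begin{proof}
Let $g:X\to Y$ be the given map, and let $g(x)=y$. Let $r\in(0,\diam(X)]$ be maximal with $g(B(x,r))\subset B(y,s)$. Then $\diam g(B(x,2r))\geq s$. Let $f_i:F_i\to B(x,r)$ be given by recurrence. The map $g\circ f_i$ is $\eta_0\circ\eta$-quasisymmetric. By \eqref{eq:dist}, its image has diameter at least $s/(2\eta_0(4/\delta))$. Some $F_i$ is $Q$-incompressible by Proposition \ref{prop:cover}, and this gives \eqref{eq:lowerreg}.
\end{proof}

\subsection{Finding an almost homogeneous ball}

\begin{lemma}\label{lem:regular}
Let $Y$ be a compact doubling space of diameter $1$ which satisfies \eqref{eq:lowerreg} for all $y\in Y$ and $0<s\leq1$. For an integer $m\geq1$, define $\epsilon_m>0$ by $10^{m\epsilon_m}=1+10^{-Qm}$. If $\dim_L(Y)<Q+\epsilon_m$, then there is a ball $B$ of radius $R\leq1$ such that
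\[
|A|\leq K(s/t)^Q
\]
whenever $10^{1-m}R\leq t\leq s\leq2R$ and $A\subset B$ is $t$-separated with $\diam(A)\leq s$. The constant $K\geq1$ depends only on $c$, $Q$ and the doubling constant.
\end{lemma}
\begin{proof}
For $k\geq0$, let $N_k$ be a maximal $10^{-k}$-separated set. We regard its points as vertices of level $k$, and write $|v|=k$. Assign to each vertex of level $k+1$ a nearest point of $N_k$ as its parent. Let $D_j(v)$ be the set of descendants of $v$ at level $|v|+j$, with $D_0(v)=\{v\}$. Every descendant of $v$ is within $\frac{10}9 10^{-|v|}$ of $v$.

Put $B_v=B(v,10^{-|v|}/5)$. We observe that
\begin{equation}\label{eq:desc}
\text{if $y\in B_v$, $j\geq1$, $w\in N_{|v|+j}$ and $d(y,w)<10^{-|w|}$, then $w\in D_j(v)$.}
\end{equation}
Indeed, the ancestor of $w$ at level $|v|+1$ is within $(\frac15+\frac1{10}+\frac19)10^{-|v|}<\frac12 10^{-|v|}$ of $v$. So its parent is $v$.

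We define a discrete content on the vertices. Set $\omega_0=1$ and
\[
\omega_{j+1}(v)=\min\Big\{1,\,10^{-Q}\sum_{w\in D_1(v)}\omega_j(w)\Big\}.
\]
These functions decrease to a limit $\omega$. Expanding the recursion for $j\geq1$ gives $\omega_j(v)=\sum_{u\in U}10^{-Q(|u|-|v|)}$, for a set $U$ such that each $w\in D_j(v)$ lies in $U$ or has an ancestor in $U$. By \eqref{eq:desc}, the balls $B(u,3\cdot10^{-|u|})$, $u\in U$, cover $B_v$. Hence \eqref{eq:lowerreg} gives
\[
c_1\leq\omega(v)\leq1,\qquad\text{where }c_1=30^{-Q}c.
\]
Let $S_j(v)=10^{-Qj}\sum_{w\in D_j(v)}\omega(w)$. The recursion shows that $S_j(v)$ is nondecreasing in $j$, with $S_0=\omega$. Also,
\begin{equation}\label{eq:semigroup}
S_{j+i}(v)=10^{-Qj}\sum_{u\in D_j(v)}S_i(u).
\end{equation}

Suppose that $S_m(v)\geq10^{m\epsilon_m}\omega(v)$ for every $v$. Iterating \eqref{eq:semigroup} gives $|D_{jm}(v)|\geq c_110^{(Q+\epsilon_m)jm}$ for all $v$ and $j$. The set $D_{jm}(v)$ is $10^{-|v|-jm}$-separated. Moreover, every ball of radius $r\leq1$ contains all descendants of some vertex $v$ with $10^{-|v|}\geq r/30$. It follows that $\dim_L(Y)\geq Q+\epsilon_m$, contrary to our assumption.

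So some $v$ satisfies $S_m(v)-\omega(v)\leq10^{-Qm}$. Let $u\in D_j(v)$ and $i+j\leq m$. By \eqref{eq:semigroup} and monotonicity,
\[
10^{-Qj}(S_i(u)-\omega(u))\leq S_{j+i}(v)-S_j(v)\leq10^{-Qm}.
\]
Therefore $S_i(u)\leq2$, and
\begin{equation}\label{eq:count}
|D_i(u)|\leq2c_1^{-1}10^{Qi}.
\end{equation}

Take $B=B_v$ and $k=|v|$, so that $R=10^{-k}/5$. Let $A,s,t$ be as in the statement. Let $l$ be the least integer with $2\cdot10^{-k-l}\leq t$, and let $j$ be the largest integer with $10^{-k-j}\geq s$. Then $0\leq j<l\leq m$ and $10^{l-j}\leq200s/t$.

Assign to each point of $A$ a vertex of level $k+l$ at distance less than $10^{-k-l}$. These vertices are distinct, and they lie in $D_l(v)$ by \eqref{eq:desc}. Their ancestors at level $k+j$ form a $10^{-k-j}$-separated set of diameter at most $7\cdot10^{-k-j}$. By doubling, there are boundedly many such ancestors. Applying \eqref{eq:count} to each of them, with $i=l-j$, proves the lemma.
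\end{proof}

\subsection{Gluing homogeneous metrics}

\begin{lemma}\label{lem:glue}
Let $(X,d)$ be compact and uniformly perfect, and let $Q>0$. Let $F_1,\dots,F_n$ be compact sets of positive diameter whose interiors cover $X$. Suppose that each $F_i$ carries a $Q$-homogeneous metric $d_i$ for which the identity $(F_i,d)\to(F_i,d_i)$ is $\eta$-quasisymmetric. Then $X$ carries a $Q$-homogeneous metric $D$ for which the identity $(X,d)\to(X,D)$ is quasisymmetric.
\end{lemma}
\begin{proof}
We may assume that $F_i\neq X$ for all $i$, and that $(X,d)$ and all $(F_i,d_i)$ have diameter $1$. By \eqref{eq:dist}, there is a $C_0$ such that
\begin{equation}\label{eq:di}
\frac1{2\eta(1/d(x,y))}\leq d_i(x,y)\leq\eta(C_0d(x,y))\qquad\text{for distinct }x,y\in F_i.
\end{equation}
Put $\varphi_i(x)=\dist(x,X\setminus F_i)$ and $B_i(x)=\oB(x,\varphi_i(x)/2)$, both with respect to $d$. By compactness, $\lambda=\min_x\max_i\varphi_i(x)>0$. Let $a$ be the uniform perfectness constant, and choose $\beta\geq1$ with $a^\beta\leq1/\eta(a^{-2})$. We claim that
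\begin{equation}\label{eq:holder}
d_i(x,y)\gtrsim d(x,y)^\beta\qquad\text{if }\varphi_i(x)\geq\lambda\text{ and }y\in F_i.
\end{equation}
To see this, choose points $y_k$, $k\geq0$, with $a^{k+1}\lambda/2\leq d(x,y_k)\leq a^k\lambda/2$. They lie in $F_i$. We have $d_i(x,y_0)\gtrsim1$ and $d_i(x,y_{k+1})\geq a^\beta d_i(x,y_k)$. For $y\neq x$, let $k\geq0$ be least with $a^k\lambda/2\leq d(x,y)$. Then $\eta(1)d_i(x,y)\geq d_i(x,y_k)\gtrsim a^{k\beta}\gtrsim d(x,y)^\beta$.

\smallskip
\emph{Construction of $D$.} For $z$ with $\varphi_i(z)>0$, let
\[
t_{i,z}=\min\big\{1,\ \inf\{d_i(z,y):y\in F_i\setminus B_i(z)\}\big\},
\]
where $\inf\emptyset=\infty$. Set $u_{i,z}=\max\{t_{i,z}-d_i(z,\cdot),0\}$ on $F_i$, and $u_{i,z}=0$ elsewhere. Define
\[
D_i(x,y)=\sup_{z:\,\varphi_i(z)>0}\varphi_i(z)^\beta|u_{i,z}(x)-u_{i,z}(y)|,\qquad D=\max_iD_i.
\]
Each $D_i$ is a pseudometric. We show that, for $x\neq y$,
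\begin{equation}\label{eq:D}
D(x,y)\asymp\max\Big(\{d(x,y)^\beta\}\cup\{\varphi_i(x)^\beta d_i(x,y):i\text{ such that }y\in B_i(x)\}\Big).
\end{equation}
In particular, $D$ is a metric.

The function $u_{i,z}$ vanishes outside $B_i(z)$. So only points $z$ with $\varphi_i(z)\leq2(\varphi_i(x)+d(x,y))$ contribute to $D_i(x,y)$. If $y\in B_i(x)$, this gives $D_i(x,y)\leq3^\beta\varphi_i(x)^\beta d_i(x,y)$. Otherwise $\varphi_i(x)<2d(x,y)$, and $D_i(x,y)\leq6^\beta d(x,y)^\beta$. This is the upper bound.

For the lower bound, take $z=x$. If $y\in B_i(x)$, then $d_i(x,y)\leq\eta(1)t_{i,x}$ by quasisymmetry. Hence $D_i(x,y)\geq\varphi_i(x)^\beta d_i(x,y)/\eta(1)$. Next choose $i$ with $\varphi_i(x)\geq\lambda$. Then $t_{i,x}\gtrsim1$ by \eqref{eq:di}. The difference $u_{i,x}(x)-u_{i,x}(y)$ equals $\min\{t_{i,x},d_i(x,y)\}$ for $y\in F_i$, and it equals $t_{i,x}$ otherwise. So \eqref{eq:holder} gives $D_i(x,y)\gtrsim d(x,y)^\beta$, which completes the proof of \eqref{eq:D}.

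\smallskip
\emph{Quasisymmetry.} Let $y,z\neq x$ and $\tau=d(x,y)/d(x,z)$. We estimate each term on the right of \eqref{eq:D}. First, $d(x,y)^\beta\lesssim\tau^\beta D(x,z)$. Now suppose that $y\in B_i(x)$. If also $z\in B_i(x)$, then $\varphi_i(x)^\beta d_i(x,y)\lesssim\eta(\tau)D(x,z)$. If $z\notin B_i(x)$, then $\varphi_i(x)^\beta\leq2^\beta d(x,z)^\beta\lesssim D(x,z)$, while $d_i(x,y)\leq\eta(C_0\tau)$ by \eqref{eq:di}. Altogether,
\[
D(x,y)\lesssim\big(\tau^\beta+\eta(\tau)+\eta(C_0\tau)\big)D(x,z).
\]

\smallskip
\emph{Homogeneity.} Let $A$ be a finite set with at least two points, whose mutual $D$-distances lie in $[t,s]$. Let $R$ be its $d$-diameter, so that $R^\beta\lesssim s$. For $x\in A$, let $x'$ be a $d$-nearest point of $A\setminus\{x\}$.

By compactness, boundedly many $x\in A$ have $d(x,x')>\lambda/2$. For each other $x\in A$, \eqref{eq:holder} and \eqref{eq:D} give an index $i$ with
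\[
x'\in B_i(x)\qquad\text{and}\qquad\varphi_i(x)^\beta d_i(x,x')\gtrsim t.
\]
Let $A_{i,k}$ consist of the points $x$ with this index $i$ and with $2^{-k-1}<\varphi_i(x)\leq2^{-k}$. For distinct $x,y\in A_{i,k}$ we have
\[
\eta(1)d_i(x,y)\geq d_i(x,x')\gtrsim2^{k\beta}t.
\]
Since $d_i\leq1$, we also have $2^{k\beta}t\lesssim1$ whenever $A_{i,k}\neq\emptyset$. Homogeneity of $d_i$ thus gives $|A_{i,k}|\lesssim(2^{-k\beta}/t)^Q$. The sum of these bounds over all $k$ with $2^{-k}\leq4R$ is $\lesssim(R^\beta/t)^Q\lesssim(s/t)^Q$.

Suppose instead that $2^{-k}>4R$ and $x\in A_{i,k}$. Then $\varphi_i(x)>2R$, so $A\subset B_i(x)$. By \eqref{eq:D}, the $d_i$-diameter of $A_{i,k}$ is $\lesssim2^{k\beta}s$, and hence $|A_{i,k}|\lesssim(s/t)^Q$. Since $\varphi_i$ varies by at most $R$ on $A$, this case occurs for at most two values of $k$ for each $i$. We conclude that $|A|\lesssim(s/t)^Q$.
\end{proof}

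\subsection{Proof of the attainment theorem}

\begin{proof}[Proof of Theorem \ref{thm:attain}]
Let $Y\sim_{q.s.}X$. By \eqref{eq:lowerreg}, at least $c(R/2r)^Q$ balls of radius $r$ are needed to cover a ball of radius $R\leq\diam(Y)$ in $Y$. Thus $Q\leq\dim_L(Y)\leq\dim_H(Y)$. This proves the first assertion and shows that (2) implies (3). It is standard that (1) implies (2).

Assume (3). After rescaling and passing to a subsequence, we have $\diam(Y_m)=1$ and $\dim_L(Y_m)<Q+\epsilon_m$ for all $m$. The spaces $Y_m$ are uniformly doubling, and by Lemma \ref{lem:balls} they satisfy \eqref{eq:lowerreg} with one constant. Lemma \ref{lem:regular} gives balls $B_m\subset Y_m$ of radius $R_m$, with a constant $K$ independent of $m$.

Rescale the closure of $B_m$ by $1/R_m$, and embed all the resulting spaces in one compact space $W'$. Fix $i$. Lemma \ref{lem:balls} gives $\eta_1$-quasisymmetric maps $f_{i,m}:F_i\to B_m\subset W'$ whose images have diameter at least $\delta_1$. By Lemma \ref{lem:limit}, a subsequence of these images converges to $f_i(F_i)$, for some $\eta_1$-quasisymmetric map $f_i$.

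Let $A\subset f_i(F_i)$ be a finite set with at least two points, whose mutual distances lie in $[t,s]$. For large $m$ in the subsequence, $A$ is approximated by a subset of $B_m$ of the same cardinality, with rescaled mutual distances in $[t/2,\min\{2s,2\}]$. Once $10^{1-m}\leq t/2$, Lemma \ref{lem:regular} gives $|A|\leq K(4s/t)^Q$. So the metric on $F_i$ pulled back by $f_i$ is $Q$-homogeneous.

Lemma \ref{lem:glue} now gives a $Q$-homogeneous space $Y\sim_{q.s.}X$. A ball of radius $r$ in $Y$ is covered by $\lesssim(r/t)^Q$ balls of radius $t$, for every $t\leq r$. Therefore $\cH^Q(B(y,r))\lesssim r^Q$. The opposite inequality follows from Lemma \ref{lem:balls} applied to $Y$. Hence $Y$ is $Q$-Ahlfors regular.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:carpet}]
The set $S^k$ is self-similar with the open set condition, and it contains a segment. So Theorems \ref{thm:equality} and \ref{thm:attain} apply to it, by Example \ref{ex:osc}. By \cite[Theorem 1.1]{AEB}, $S^k$ does not attain its Ahlfors regular conformal dimension when $k\geq2$. Thus condition (1) of Theorem \ref{thm:attain} fails, and so does (2).
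\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:groups}]
Hausdorff dimension is at least topological dimension, so in both cases $\dim_H(Y)=\dim_{CH}(\partial G)$. Call this number $Q$. By Example \ref{ex:group} and Theorems \ref{thm:equality} and \ref{thm:attain}, there is a $Q$-Ahlfors regular space $Y'\sim_{q.s.}\partial G$, and $Q=\dim_{CAR}(Y')$.

The action of $G$ on $Y'$ is uniformly quasi-M\"obius, has no global fixed point, and is cocompact on distinct triples. Bonk and Kleiner proved two facts about compact $Q$-Ahlfors regular spaces with such an action. If $Q>1$ is the Ahlfors regular conformal dimension, the space is $Q$-Loewner \cite[Theorem 1.3]{BK05}. If $Q=n\geq1$ is the topological dimension, the space is quasisymmetric to the standard $n$-sphere \cite[Theorem 1.1]{BK02}. These give (1) and (2).
\end{proof}

We finish by showing that recurrence cannot be removed from Theorem \ref{thm:attain}.

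\begin{example}\label{ex:comb}
Let $X\subset\R^2$ consist of the base $J=[0,1]\times\{0\}$ and the teeth
\[
T_{n,k}=\{k2^{-n}\}\times[0,2^{-n}],\qquad n\geq1,\quad 0<k<2^n,\quad k\text{ odd}.
\]
A ball of radius $r\leq1$ is covered by boundedly many segments and similar copies of $X$, all of diameter comparable to $r$. So $X$ is piecewise quasiself-similar. A ball of radius $R$ is covered by $\lesssim(R/r)\log(2R/r)$ balls of radius $r<R$. Hence $\dim_H(X)=\dim_A(X)=1$. Since $X$ is connected, all three conformal dimensions equal $1$, and $X$ itself satisfies (2).

Let $f$ be any $\eta$-quasisymmetric map on $X$, and let $J_{n,k}\subset J$ be the segment of length $2^{1-n}$ centered at the foot of $T_{n,k}$. Applying \eqref{eq:dist} to $T_{n,k}\subset T_{n,k}\cup J_{n,k}$ gives $\diam f(T_{n,k})\geq\diam f(J_{n,k})/(2\eta(2))$. For fixed $n$, the segments $J_{n,k}$ cover $J$, and therefore
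\[
\sum_k\cH^1(f(T_{n,k}))\geq\sum_k\diam f(T_{n,k})\geq\frac{\diam f(J)}{2\eta(2)}.
\]
The teeth are disjoint, so summing over $n$ gives $\cH^1(f(X))=\infty$. Thus no quasisymmetric image of $X$ is $1$-Ahlfors regular.
\end{example}

In this example the conformal Assouad dimension is still attained. We do not know whether, without recurrence, attainment of $\dim_{CH}$ implies attainment of $\dim_{CA}$ for all quasiself-similar spaces.

\begin{thebibliography}{99}

\bibitem{AEB} R. Anttila and S. Eriksson-Bique, \emph{Cartesian products of Sierpi\'nski carpets do not attain their conformal dimension}, arXiv:2604.19600.

\bibitem{AEBR} R. Anttila, S. Eriksson-Bique and L. Rainio, \emph{Conformal dimension and its attainment on self-similar Laakso-type fractal spaces}, arXiv:2601.14241.

\bibitem{Az} J. Azzam, \emph{Hausdorff dimension of wiggly metric spaces}, Ark. Mat. 53 (2015), 1--36.

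\bibitem{BK02} M. Bonk and B. Kleiner, \emph{Rigidity for quasi-M\"obius group actions}, J. Differential Geom. 61 (2002), 81--106.

\bibitem{BK05} M. Bonk and B. Kleiner, \emph{Conformal dimension and Gromov hyperbolic groups with 2-sphere boundary}, Geom. Topol. 9 (2005), 219--246.

\bibitem{BP} M. Bourdon and H. Pajot, \emph{Cohomologie $\ell_p$ et espaces de Besov}, J. Reine Angew. Math. 558 (2003), 85--108.

\bibitem{CP} M. Carrasco Piaggio, \emph{On the conformal gauge of a compact metric space}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 495--548.

\bibitem{EB} S. Eriksson-Bique, \emph{Equality of different definitions of conformal dimension for quasiself-similar and CLP spaces}, Ann. Fenn. Math. 49 (2024), 405--436.

\bibitem{Fa} K. Falconer, \emph{Fractal Geometry: Mathematical Foundations and Applications}, 2nd ed., Wiley, 2003.

\bibitem{FHOR} J. M. Fraser, A. M. Henderson, E. J. Olson and J. C. Robinson, \emph{On the Assouad dimension of self-similar sets with overlaps}, Adv. Math. 273 (2015), 188--214.

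\bibitem{FHKY} J. M. Fraser, D. C. Howroyd, A. K\"aenm\"aki and H. Yu, \emph{On the Hausdorff dimension of microsets}, Proc. Amer. Math. Soc. 147 (2019), 4921--4936.

\bibitem{FY} J. M. Fraser and H. Yu, \emph{Arithmetic patches, weak tangents, and dimension}, Bull. Lond. Math. Soc. 50 (2018), 85--95.

\bibitem{Fu} H. Furstenberg, \emph{Ergodic fractal measures and dimension conservation}, Ergodic Theory Dynam. Systems 28 (2008), 405--422.

\bibitem{GH} \'E. Ghys and P. de la Harpe (eds.), \emph{Sur les groupes hyperboliques d'apr\`es Mikhael Gromov}, Birkh\"auser, 1990.

\bibitem{Gr} M. Gromov, \emph{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--78.

\bibitem{He} J. Heinonen, \emph{Lectures on Analysis on Metric Spaces}, Springer, 2001.

\bibitem{KLV} A. K\"aenm\"aki, J. Lehrb\"ack and M. Vuorinen, \emph{Dimensions, Whitney covers, and tubular neighborhoods}, Indiana Univ. Math. J. 62 (2013), 1861--1889.

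\bibitem{KOR} A. K\"aenm\"aki, T. Ojala and E. Rossi, \emph{Rigidity of quasisymmetric mappings on self-affine carpets}, Int. Math. Res. Not. (2018), 3769--3799.

\bibitem{KL} S. Keith and T. Laakso, \emph{Conformal Assouad dimension and modulus}, Geom. Funct. Anal. 14 (2004), 1278--1321.

\bibitem{MT} J. M. Mackay and J. T. Tyson, \emph{Conformal Dimension: Theory and Application}, University Lecture Series 54, Amer. Math. Soc., 2010.

\bibitem{Mu} M. Murugan, \emph{Conformal Assouad dimension as the critical exponent for combinatorial modulus}, Ann. Fenn. Math. 48 (2023), 453--491.

\bibitem{Pa} P. Pansu, \emph{Dimension conforme et sph\`ere \`a l'infini des vari\'et\'es \`a courbure n\'egative}, Ann. Acad. Sci. Fenn. Ser. A I Math. 14 (1989), 177--212.

\bibitem{Ty} J. T. Tyson, \emph{Sets of minimal Hausdorff dimension for quasiconformal maps}, Proc. Amer. Math. Soc. 128 (2000), 3361--3367.

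\bibitem{Ty26} J. T. Tyson, \emph{Quasiconformal and Sobolev distortion of dimension}, arXiv:2603.11217.

\end{thebibliography}

\end{document}
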